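# Dynamic ASEP in 2+1 dimensions, $q$-Racah polynomials and the limit profile for lozenge tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the dynamic ASEP and its one-particle duality to many non-intersecting height functions, that is, to lozenge tilings of a hexagon. At $q=1$ the new process is the tower-move chain of Luby, Randall and Sinclair. Under weak asymmetry we prove that its fluctuations converge to an explicit infinite family of independent stochastic heat equations. We then start from the highest tiling and find the asymptotic law of the whole microscopic configuration during the last stage of relaxation. In particular, the total variation distance to equilibrium has an explicit error-function profile.

## 1. Introduction

Our first result (Theorem 2.3) extends the dynamic ASEP of Borodin [B], together with the one-particle case of the duality of Borodin and Corwin [BC], from one height function to any number of non-intersecting ones. The state is then a lozenge tiling of a hexagon, hence a two-dimensional surface. The reversible law is the $q$-Racah measure of Borodin, Gorin and Rains [BGR]. At $q=1$ the process is the chain of Luby, Randall and Sinclair [LRS], and the duality becomes an identity of Wilson [W]. This extension is elementary, and it is the starting point for two limit theorems.

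Borodin and Corwin asked which other systems share their duality, which stochastic PDEs it leads to, and what role the Askey scheme plays. For one height function, Corwin, Ghosal and Matetski [CGM] obtained a space-time Ornstein–Uhlenbeck limit, and Groenevelt and Wagenaar [GW] found $q$-Racah dualities. Our second result (Theorem 2.5) gives the stochastic PDE limit of the surface. In a Chebyshev basis adapted to the arctic curve, it splits into independent one-dimensional equations. The duality governs only the first of them. The static Gaussian limit is due to Duits [D] and to Duits, Duse and Liu [DDL]. For $q=1$ on the torus, the hydrodynamic limit was proved by Laslier and Toninelli [LT].

The third and main result (Theorem 2.6) concerns step initial data. Within the window in which equilibrium is reached, the law of the entire tiling is asymptotically an explicit exponential tilt of the stationary law. For example, take $q=1$ and the regular hexagon of side $n$. At time $4\pi^{-2}n^2(\log n+c)$, the total variation distance to the uniform measure converges to
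$$\operatorname{erf}\Big(\frac{2e^{-c}}{\sqrt3\,\pi}\Big).\tag{1.1}$$

In these time units, Wilson [W] placed the mixing time between $2\pi^{-2}n^2\log n$ and $12\pi^{-2}n^2\log n$, and predicted the constant $4\pi^{-2}$. Formula (1.1) gives that constant, the window and the profile for the extremal initial states. We do not prove that these states are the slowest.

For one-dimensional interfaces, Lacoin proved cutoff on the segment [L1] and found the profile on the circle [L2]. For surfaces, Ganguly and Gheissari [GG] proved cutoff for the lattice free field and left its profile open. Aggarwal and Toninelli [AT] found the mixing exponent of single-flip dynamics on the hexagon. We know of no earlier limit profile for the dynamics of a rough two-dimensional surface.

Like [L1], we combine the censoring inequality of Peres and Winkler [PW] with a skeleton of a few columns. As explained in [GG], that method meets an obstacle in two dimensions, because a column has unboundedly many degrees of freedom. The orthogonal polynomials remove this obstacle. They diagonalize the Markov chain formed by the columns, as the $q^{-1}$-Hermite polynomials do in [BC], and their recurrence shows that this chain turns $\ell^1$ closeness into total variation closeness.

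#### Outline

Section 2 states the results and two lemmas about the stationary measure. Sections 3, 4 and 5 prove Theorems 2.3, 2.5 and 2.6. Section 6 proves the two lemmas.

## 2. Main results

### 2.1. $q$-deformed functions

Let $q=e^{-2\epsilon}\in(0,1]$, $\alpha\in[0,\infty]$ and $\rho=(\alpha-1)/(\alpha+1)$. Put
$$[k]=\frac{\sinh k\epsilon}{\sinh\epsilon},\qquad F(s)=\frac{\sinh\epsilon s+\rho\cosh\epsilon s}{\sinh\epsilon},\qquad g(s)=\cosh\epsilon s+\rho\sinh\epsilon s .$$
At $q=1$ set $[k]=k$, $F(s)=s$ and $g=1$. The function $F$ is a multiple of the function $\mathbf f$ of [BC]. The function $g$ is positive and log-convex, and
$$F(s+k)-F(s-k)=2[k]g(s),\qquad F(s+k)+F(s-k)=2\cosh(k\epsilon)F(s).\tag{2.1}$$

### 2.2. Dynamic ASEP with $N$ height functions

**Definition 2.1.** Fix integers $N\ge1$ and $0<S<T$, and let $D=2S-T$. A *configuration* $\mathbf s$ consists of paths $s^1_x<\dots<s^N_x$, $0\le x\le T$, with steps $\pm1$ and endpoints $s^i_0=2i-N-1$, $s^i_T=s^i_0+D$. Configurations are in bijection with lozenge tilings of the hexagon with sides $N,S,T-S$.

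The *column* at $x$ is $\xi_x=\{s^1_x,\dots,s^N_x\}$. The other integers of the same parity are its *holes*. For $0<x<T$, a hole $y$ is exchanged with a point $z\in\xi_x$ at rate
$$c(y,z)=\frac{2g(z)}{|F(z)-F(y)|},$$
provided that no hole lies between them and the result is a configuration. We denote the generator by $\mathcal L$.

A move flips a tower of $|z-y|/2$ adjacent corners. Since $g(y)c(y,z)$ is symmetric, the process is reversible for
$$\mathbb P(\mathbf s)\propto\prod_{i,x}g(s^i_x)^{-1}.$$
This is the imaginary $q$-Racah measure of [BGR]. The symbol $\mathbb E$ and the norms $\|\cdot\|_p$ refer to $\mathbb P$.

**Remark 2.2.** For $N=1$, $q^{1/2}\mathcal L$ generates the dynamic ASEP with fixed endpoints. For $q=1$, a tower of $k$ corners flips at rate $1/k$. This is the chain of [LRS], run at $2N(T-1)$ steps per unit time.

### 2.3. Markov duality

Let $Z_x=\sum_{s\in\xi_x}F(s)$.

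**Theorem 2.3.** *For $0<x<T$,*
$$\mathcal LZ_x=Z_{x-1}+Z_{x+1}-[2]Z_x.\tag{2.2}$$
*The spectral gap of $\mathcal L$ is $\gamma=[2]-2\cos(\pi/T)$.*

Thus $q^{-x/2}Z_x$ is a duality function between $q^{1/2}\mathcal L$ and one ASEP particle with left rate $1$ and right rate $q$, stopped at $0$ and $T$.

### 2.4. The stationary measure and $q$-Racah polynomials

Let $\omega$ be a single path from $(1-N,0)$ to $(T+N-1,D)$, chosen with weight $\prod_x g(\omega_x)^{-1}$. Let $w_x$ be the law of $\omega_x$ and $\mathfrak X_x$ its support. Orthonormalizing $\sqrt{w_x}F^k$, $k=0,1,\dots$, gives a basis $\phi^x_k$ of $\ell^2(\mathfrak X_x)$ with
$$F\phi_k=a_{k+1}\phi_{k+1}+b_k\phi_k+a_k\phi_{k-1}.$$
By [BGR, Section 4], $\phi_k/\sqrt{w_x}$ is a $q$-Racah polynomial in $F$. In our variables its recurrence coefficients [KLS, Section 14.2] are
$$\begin{aligned}a_{N+j}^2&=\frac{4[N+j][x-j][T-x-j][S-j][T-S-j][T+N-j]\,g(S-j)\,g(S-T+j)}{[T-2j-1][T-2j]^2[T-2j+1]},\\ \sum_{k<N+j}b_k&=[N+j]\,\frac{[T-x-j]F(0)+[x-j]F(D)}{[T-2j]}.\end{aligned}\tag{2.3}$$

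For a partition $\kappa$ inside the $N\times(|\mathfrak X_x|-N)$ rectangle, define
$$Q^x_\kappa(\xi)=\frac{\det[\phi^x_{\kappa_i+N-i}(s)]_{i\le N,\,s\in\xi}}{\det[\phi^x_{N-i}(s)]_{i\le N,\,s\in\xi}},\qquad \sigma^x_k=\Big(\frac{[x+N-k][T-x+N-1-k]}{[x+N][T-x+N-1]}\Big)^{1/2}.$$
The next lemma restates the determinantal structure found in [BGR].

**Lemma 2.4.** *We have $\mathbb P(\xi_x=\xi)=\det[\phi^x_k(s)]^2_{k<N,\,s\in\xi}$, and the $Q^x_\kappa$ are orthonormal for this law. For $x<x'$, the joint law of $(\xi_x,\xi_{x'})$ has the density*
$$\mathsf k(\xi,\xi')=\sum_\kappa\sigma_\kappa^{x,x'}Q^x_\kappa(\xi)Q^{x'}_\kappa(\xi'),\qquad \sigma^{x,x'}_\kappa=\prod_{z=x}^{x'-1}\prod_{i=1}^N\frac{\sigma^z_{\kappa_i+N-i}}{\sigma^z_{N-i}},\tag{2.4}$$
*with respect to the product of its marginals. The sum is over partitions that fit both rectangles.*

*Proof.* When $r$ steps remain, $\omega$ moves from $s$ to $s+1$ with probability
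$$\frac{F(D)-F(s-r)}{F(s+r)-F(s-r)}.\tag{2.5}$$
Indeed, this chain ends at $D$, and by (2.1) it weights a peak against a valley in the ratio $g(s-1):g(s+1)$.

Write $F_\pm=F(s\pm1)$. The transition operator sends $F^k$ to
$$\frac{F_+^k+F_-^k}2+\frac{F(D)-\cosh(r\epsilon)F}{[r]}\cdot\frac{F_+^k-F_-^k}{F_+-F_-}.$$
Since $F_++F_-=[2]F$ and $F_+F_--F^2$ is constant, this is a polynomial in $F$ with leading term $F^k[r-k]/[r]$. The same computation applies to the reversed chain, whose operator is the adjoint. Hence
$$\hat P_x(s,s'):=\frac{\operatorname{Prob}(\omega_x=s,\ \omega_{x+1}=s')}{\sqrt{w_x(s)w_{x+1}(s')}}=\sum_k\sigma^x_k\phi^x_k(s)\phi^{x+1}_k(s').$$
The weight $\mathbb P(\mathbf s)$ is proportional to the product of $\hat P$ over all steps of all paths, and $|\mathfrak X_0|=|\mathfrak X_T|=N$. The claims now follow from the Lindström–Gessel–Viennot and Cauchy–Binet formulas. ∎

In particular $Q_{(1)}^x=(Z_x-\mathbb EZ_x)/a_N$, and for $x\le x'$,
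$$\operatorname{Cov}(Z_x,Z_{x'})=\chi\frac{[x][T-x']}{[T]},\qquad \chi=\frac{4[N][S][T-S][T+N]g(S)g(S-T)}{[T-1][T][T+1]}.\tag{2.6}$$

### 2.5. The stochastic PDE limit

From now on $T\to\infty$, with $N/T$ converging in $(0,\infty)$ and $S/T$ converging in $(0,1)$. We take $q=e^{-2\beta/T}$, where $\beta\ge0$ and $\alpha$ are fixed. On the hexagon we then have $g\asymp1$ and $F=O(T)$. Also $\chi\asymp T$ and
$$T^2\gamma\to\lambda:=\pi^2+\beta^2.$$
Time is measured in units of $T^2$, so that $P_t=e^{tT^2\mathcal L}$. Constants $c,C$ never depend on $T$.

Put $\mathsf y_x(s)=(F(s)-b_N)/2a_N$. The liquid region of the tiling is $|\mathsf y|<1$. Let $\mathsf T_n$ be a smooth function that agrees with the $n$-th Chebyshev polynomial on $[-2,2]$ and has bounded derivatives, with $\mathsf T_1(\mathsf y)=\mathsf y$ everywhere. Define the *modes*
$$\mathcal Z_n(x)=\frac{2a_N}{n\sqrt{\chi T}}\Big(\sum_{s\in\xi_x}\mathsf T_n(\mathsf y_x(s))-\mathbb E\sum_{s\in\xi_x}\mathsf T_n(\mathsf y_x(s))\Big).$$
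On $(0,1)$, consider the operators with form domain $H^1_0$ given by
$$\mathsf A_n=-\partial_{\mathsf x}^2+\beta^2+\frac{n^2-1}{4\mathsf a(\mathsf x)^4},\qquad \mathsf a(\mathsf x)^2=\frac{\sinh(\beta\mathsf x)\sinh(\beta(1-\mathsf x))}{\beta\sinh\beta}.$$
Formulas at $\beta=0$ are understood as limits.

**Theorem 2.5.** *Start the process from $\mathbb P$. The modes $\mathcal Z_n(\lfloor\mathsf xT\rfloor)$ converge, in finite-dimensional distributions in $(n,\mathsf x,t)$, to the stationary solutions of*
$$\partial_t\mathsf Z_n=-\mathsf A_n\mathsf Z_n+\sqrt2\,\dot W_n,\qquad n\ge1,$$
*where the $\dot W_n$ are independent space-time white noises.*

### 2.6. Step initial data

Let $\mathbf s^+$ and $\mathbf s^-$ be the highest and lowest configurations. In $\mathbf s^+$ every path makes all of its up steps first, so this is step initial data. By (2.2) and (2.6),
$$\Phi=\sqrt{\frac{2\gamma}{\chi T}}\sum_x\sin\frac{\pi x}T\,(Z_x-\mathbb EZ_x)$$
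has variance $1$ and satisfies $\mathcal L\Phi=-\gamma\Phi$. Evaluating $\mathcal L\Phi$ at $\mathbf s^\pm$ gives
$$\Phi(\mathbf s^+)=\frac{2\sqrt2\,[N]g(S)\sin(\pi S/T)}{\sqrt{\gamma\chi T}}\asymp T,\qquad \Phi(\mathbf s^-)=-\frac{g(S-T)}{g(S)}\Phi(\mathbf s^+).$$
Put $t_*=(T^2\gamma)^{-1}\log\Phi(\mathbf s^+)$. Let $\mu_t$ be the law at time $t_*+t$ of the process started from $\mathbf s^+$.

**Theorem 2.6.** *Fix $t\in\mathbb R$ and let $m=e^{-\lambda t}$. The densities $d\mu_t/d\mathbb P$ are uniformly integrable, and*
$$\frac{d\mu_t}{d\mathbb P}-\exp\Big(m\Phi-\frac{m^2}2\Big)\to0\quad\text{in $\mathbb P$-probability}.$$
*Consequently*
$$\|\mu_t-\mathbb P\|_{\rm TV}\to\operatorname{erf}\Big(\frac{e^{-\lambda t}}{2\sqrt2}\Big).$$

For $q=1$ and $N=S=T/2=n$ we have $\Phi(\mathbf s^+)\sim4\sqrt2\,n/(\sqrt3\pi)$, which gives (1.1).

**Corollary 2.7.** *Start the process from $\mathbf s^+$.*

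*(a) At times $t_*+t$, $t\in\mathbb R$, the modes converge in finite-dimensional distributions to $\mathsf Z_n(t,\mathsf x)+\mathbf 1_{n=1}\sqrt{2/\lambda}\,e^{-\lambda t}\sin\pi\mathsf x$.*

*(b) If $T^2\gamma\, t=\log|\Phi(\mathbf s^+)\Phi(\mathbf s^-)|+c$ with $c$ fixed, then $P_t(\mathbf s^+,\mathbf s^-)/\mathbb P(\mathbf s^-)\to\exp(-e^{-c})$.*

The proofs use two lemmas about $\mathbb P$, both proved in Section 6. Below, $K_0$ is a large constant. A *stack* of size $n$ at $x$ consists of $n$ paths occupying consecutive sites of column $x$, all with a peak there or all with a valley there.

**Lemma 2.8.** *The following hold under $\mathbb P$.*

*(a) The modes converge, with all moments and locally uniformly in $\mathsf x\in(0,1)$, to independent centred Gaussian processes with covariances $\mathsf A_n^{-1}$. In every column, $\operatorname{Var}\sum_{s\in\xi_x}G(s)\le CT^2\operatorname{Lip}(G)^2$.*

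*(b) Let $K_0\le K\le2\log T$ and $T/4K\le x\le T-T/4K$. Each of the sets $\{s\in\mathfrak X_x:\pm\mathsf y_x(s)>1+K^{-3}\}$ is either full with probability at least $1-e^{-\sqrt T}$, or vacant with such probability.*

*(c) Locally uniformly in $x/T\in(0,1)$, a stack of size $n$ at a given position has probability at most $Ce^{-cn}$.*

The *skeleton* at scale $K$ consists of the columns $x_j=\lfloor jT/2K\rfloor$, $0\le j\le2K$. Let $\Pi$ be the Markov kernel that resamples from $\mathbb P$ given the columns with even $j$. Define $\Pi'$ in the same way with odd $j$. Put
$$d_x(\mathbf s,\mathbf s')=\frac1T\sum_i|s^i_x-s'^i_x|.$$
We call a sequence of laws *contiguous* if events of vanishing $\mathbb P$-probability have vanishing probability under it.

**Definition 2.9.** A sequence of laws is *tame* if, for each fixed $\mathsf x\in(0,1)$, its column at $x=\lfloor\mathsf xT\rfloor$ can be coupled to that of a contiguous sequence with two properties. First, $d_x$ is tight. Second, for every $\eta>0$ the two columns agree on $\{|\mathsf y_x|>1+\eta\}$ with probability tending to one.

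**Lemma 2.10.** *Let $K\ge K_0$. In (a) and (b), $K$ is fixed.*

*(a) If $\mu$ is tame, then $\mu\Pi\Pi'$ is contiguous.*

*(b) If $\mu,\mu'$ are tame and the modes on the even skeleton have the same joint limit law under both, then $\|\mu\Pi\Pi'-\mu'\Pi\Pi'\|_{\rm TV}\to0$.*

*(c) If $K\le2\log T$, there is an event $\mathcal G_K$ with $\mathbb P(\mathcal G_K)\ge1-e^{-K}$ and the following property. If $\mathbf s\in\mathcal G_K$ and $d_{x_j}(\mathbf s,\mathbf s')\le e^{-K^{3/2}}$ for all even $j$, then $\|\delta_{\mathbf s}\Pi\Pi'-\delta_{\mathbf s'}\Pi\Pi'\|_{\rm TV}\le e^{-K}$.*

To prove Theorem 2.6, we first show that $\mu_t$ is tame. Part (a) then lets us apply the stationary limit theorem to $\mu_t$, although its density is not yet under control. This identifies the limit of the modes. Part (b) turns that limit into a total variation statement on one skeleton. Part (c) carries it through finer and finer skeletons, in an arbitrarily short total time.

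## 3. Proof of Theorem 2.3

Give a hole $y$ in column $x$ the label $p=(x,k)$, where $k=y-2\#\{i:s^i_x<y\}$, and write $y_p=y$. The constraints on the paths are equivalent to the interlacing conditions
$$y_p^-:=\max_\pm y_{x\pm1,k-1}<y_p<\min_\pm y_{x\pm1,k+1}=:y_p^+.$$
A move is a jump of one hole within this interval. Let $\ell_p$ be the number of jumps available to $p$. Then $\sum_k\ell_{x,k}\le N$.

For a function $R$ on $\mathbb Z$, put $B_pR=R(y_p^-)+R(y_p^+)-R(y_p-1)-R(y_p+1)$. The pair $y^+_{x,k},y^-_{x,k+2}$ is a rearrangement of the pair $y_{x\pm1,k+1}$. Summing over $k$ and passing from holes to paths, we get
$$\sum_kB_{x,k}R=\sum_{s\in\xi_x}\big(R(s-1)+R(s+1)\big)-\sum_{s\in\xi_{x-1}}R(s)-\sum_{s\in\xi_{x+1}}R(s).\tag{3.1}$$
By (2.1), the sum $\mathcal LF(y_p)=\sum_z2g(z)\operatorname{sgn}(z-y_p)$ telescopes to $B_pF$. A move changes $Z_x$ by the negative of the change in $F(y_p)$. So (3.1) with $R=F$ gives (2.2).

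We now couple all initial states. Attach to each pair $(p,z)$ a unit-intensity Poisson process of times and positive marks. At each of its points, hole $p$ jumps to $z$ if this is allowed and the mark is at most $c(y_p,z)$. The ends $y_p^\pm$ are monotone in the other holes, and $c(y,z)$ increases as $y$ approaches $z$. Hence, in two ordered configurations, one copy of a hole can jump past the other copy only if that copy also jumps to $z$. The coupling therefore preserves the pointwise order of the paths.

Any two configurations lie between their pointwise minimum and maximum. For these two, the expected difference of the $Z_x$ solves (2.2) with zero boundary values, so it decays at rate $\gamma$. The gap is thus at least $\gamma$, and the eigenfunction $\Phi$ gives equality. ∎

We record some consequences. Write $\mathbf E$ for expectation under a coupling. The last argument shows that $\mathbf E\sum_xd_x$ never exceeds $C$ times its initial value.

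For a set $\Lambda$ of columns, let $P^\Lambda_t$ be the dynamics with those columns frozen, and let $\Pi^\Lambda=P^\Lambda_\infty$. Equation (2.2) still holds off $\Lambda$. So if $\Lambda$ is the even or odd skeleton, then $P_t^\Lambda$ has gap at least $cK^2$ for every value of the frozen columns.

Let $\Gamma(v,v')=\frac12\sum_{\rm moves}c\,\nabla v\nabla v'$ and $\mathcal E=\mathbb E\Gamma$. Equations (2.2) and (2.6) give $\mathcal E(Z_x,Z_x)=\chi$. The following version of the censoring inequality uses the comparison argument of Fill and Kahn [FK]. The symbol $\succeq$ denotes stochastic domination.

**Lemma 3.1.** *If $\mu$ has an increasing density, then so does $\mu P^\Lambda_t$, and*
$$\mu P_t^\Lambda\succeq\mu P_t,\qquad\mu\succeq\mu P_t^\Lambda\succeq\mu\Pi^\Lambda\succeq\mathbb P .$$

*Proof.* If $f$ is the density of $\mu$, then $P^\Lambda_tf$ is that of $\mu P^\Lambda_t$, and it is increasing by the coupling. Every move joins comparable states. Its contribution to $\mathcal E$ is therefore nonnegative on pairs of increasing functions. For increasing $v$, differentiation now shows that $\mathbb E[P^\Lambda_rf\cdot P_{t-r}v]$ increases in $r$ and $\mathbb E[P^\Lambda_rf\cdot v]$ decreases in $r$. The last domination is the case of no frozen columns. ∎

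Put $u_\mu(x)=T^{-1}(\mu(Z_x)-\mathbb EZ_x)$. If $\mu\succeq\mu'$, a monotone coupling of the two laws satisfies
$$\mathbf Ed_x\le C\big(u_\mu(x)-u_{\mu'}(x)\big).\tag{3.2}$$

Finally, we need a second-order version of the duality. Write
$$\Sigma(R)=\sum_{0<x<T}\sum_{s\in\xi_x}R(x,s),\qquad \Gamma_p=\Gamma(F(y_p),F(y_p))=\sum_zg(z)|F(z)-F(y_p)|,$$
and $\square R(x,s)=R(x,s+1)+R(x,s-1)-R(x+1,s)-R(x-1,s)$.

**Lemma 3.2.** *Let $R(x,s)=T^2\mathsf R(x/T,F(s)/T)$ vanish at $x=0,T$, where $\mathsf R$ is locally bounded in $C^3$ uniformly in $T$. Put $\Xi=\partial_F^2R$. Then*
$$\sum_p\Xi(x,y_p)\Gamma_p=\mathcal L\Sigma(R)+\Sigma(\square R)+C_R+O\Big(\frac1T\sum_p\ell_p^3\Big).$$
*Here $C_R=O(T^2)$ is deterministic, and the last sum is over columns where $R\not\equiv0$. If $R$ is quadratic in $F$, then $\ell_p^3$ may be replaced by $\ell_p$.*

*Proof.* By (2.1),
$$(F(z+1)-F(y))^2-(F(z-1)-F(y))^2=4g(z)(F(z)-F(y))+O(1/T).$$
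Summing over $z$ gives $B_p(F-F(y_p))^2=4\Gamma_p+O(\ell_p/T)$. Expand $R$ in powers of $F-F(y_p)$. Up to the stated errors,
$$B_pR=\partial_FR\cdot B_pF+2\Xi\Gamma_p,\qquad\mathcal LR(x,y_p)=\partial_FR\cdot B_pF+\Xi\Gamma_p.$$
Subtract, sum over $p$, and use (3.1). The constant $C_R$ comes from the columns $0$ and $T$. ∎

## 4. Proof of Theorem 2.5

In this section and the next we assume Lemmas 2.8 and 2.10. By Lemma 2.8(c),
$$\mathbb E\sum_k\ell_{x,k}^4\le CT\quad\text{locally uniformly in }x/T\in(0,1).\tag{4.1}$$
Let $\mathcal C$ be the set of finite sequences $\psi=(\psi_n)$ of functions in $C_c^\infty(0,1)$. Put $\mathsf A=\bigoplus_n\mathsf A_n$ and
$$\mathcal Z(\psi)=\frac1T\sum_{n,x}\psi_n(x/T)\mathcal Z_n(x).$$

**Lemma 4.1.** *Let $G(x,s)=T\mathsf G(x/T,F(s)/T)$, where $\mathsf G$ is locally bounded in $C^2$ uniformly in $T$ and vanishes for $x/T$ outside a fixed compact subset of $(0,1)$. Then $\|\mathcal L\Sigma(G)\|_2\le C$. In particular, $\|T^2\mathcal L\mathcal Z(\psi)\|_2\le C$ for $\psi\in\mathcal C$.*

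*Proof.* Let $e=(x,u)$, where $u$ is the midpoint of two consecutive points of $\mathfrak X_x$, and put $h_e=2g(u)\#\{s\in\xi_x:s>u\}$. Up to additive constants, $Z_x=\sum_uh_{x,u}$ and $\Sigma(G)=\sum_e\Psi_eh_e$. The divided differences $\Psi_e$ are bounded and $C/T$-Lipschitz in $e$. With $\mathcal M(e,e')=\mathbb E[\mathcal Lh_e\,\mathcal Lh_{e'}]$,
$$\|\mathcal L\Sigma(G)\|_2^2=\sum_e\Psi_e^2\sum_{e'}\mathcal M(e,e')-\frac12\sum_{e,e'}(\Psi_e-\Psi_{e'})^2\mathcal M(e,e').$$

For $1<x<T-1$, the duality gives $\sum_{e'}\mathcal M(e,e')=([2]-2)\mathcal E(h_e,Z_x)\ge0$. The sum of this over $u$ is $([2]-2)\chi=O(1/T)$. So the first term is bounded.

For the second term, write $\mathcal L=\sum_p\mathcal L_p$ according to the hole that jumps. The variable $\mathcal L_ph_e$ depends only on $p$ and its four neighbours, and it has mean zero given all holes other than $p$. It vanishes unless $e$ lies in the interval of $p$, and $\sum_e|\mathcal L_ph_e|\le C\ell_p$. Thus only equal or neighbouring holes $p,p'$ contribute to $\mathcal M$.

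Suppose $p'$ is an upper neighbour of $p$. Let $z$ be the position of the other upper neighbour of $p$, and let $z'$ be that of the other lower neighbour of $p'$. On the event $z<z'$, the interval of $p'$ does not depend on $y_p$, so this event contributes zero. On its complement the two intervals overlap, and then $|e-e'|\le C(\ell_p+\ell_{p'})$. The second term is therefore at most $CT^{-2}\mathbb E\sum_p\ell_p^4$ in absolute value, where the sum is over columns within distance one of the support of $G$. This is bounded by (4.1). ∎

**Lemma 4.2.** *For $\psi,\psi'\in\mathcal C$, we have $T^2\Gamma(\mathcal Z(\psi),\mathcal Z(\psi'))\to\langle\psi,\psi'\rangle:=\sum_n\int\psi_n\psi_n'$ in $L^1$.*

*Proof.* Put $\mathsf U_{n-1}=\mathsf T_n'/n$ and $\Xi=\sum_{n,n'}\psi_n\psi'_{n'}\mathsf U_{n-1}(\mathsf y)\mathsf U_{n'-1}(\mathsf y)$. By (4.1), the left side equals $(\chi T)^{-1}\sum_p\Xi\Gamma_p+o(1)$ in $L^1$.

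Choose $R$ with $\partial_F^2R=\Xi$ and apply Lemma 3.2. Lemma 4.1 gives $\|\mathcal L\Sigma(R)\|_2=O(T)$. The function $\square R$ is $C/T$-Lipschitz in $s$, so $\Sigma(\square R)$ has standard deviation $O(T)$ by Lemma 2.8(a). Thus $\sum_p\Xi\Gamma_p$ is within $O(T)$ of its mean in $L^1$.

To find the mean, fix $x$ and let $v=\sum_{s\in\xi_x}G(s)$ with $\partial_FG=\Xi$. Then $\mathbb E\sum_k\Xi\Gamma_{x,k}=\mathcal E(v,Z_x)+O(1)$. By (2.2) and (2.4), $\mathbb E[\mathcal LZ_x\mid\xi_x]$ is a multiple of $Z_x-\mathbb EZ_x$. Testing against $Z_x$ identifies the multiple, and so
$$\mathcal E(v,Z_x)=\chi\operatorname{Cov}(v,Z_x)/\operatorname{Var}Z_x .$$
By Lemma 2.8(a) and (b), the last ratio converges to the coefficient of $\mathsf U_0$ in the Chebyshev expansion of $\Xi$. That coefficient is $\sum_n\psi_n\psi_n'$. ∎

Call a sequence of functions $v$ *negligible* if it is bounded in $L^2$ and $\mathbb E[ve^{i\mathcal Z(\psi)}]\to0$ for all $\psi\in\mathcal C$.

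**Lemma 4.3.** *If $v$ is negligible and $t>0$, then $\|P_tv\|_1\to0$.*

*Proof.* We may take $v$ real. Each $\mathcal Z_n(x_j)$ is approximated in $L^2$ by variables $\mathcal Z(\psi)$. So, along subsequences, Lemma 2.10(b) applies to the laws proportional to $(1+v_+)\mathbb P$ and $(1+v_-)\mathbb P$. It gives $\mathbb E[v\,\Pi\Pi'v']\to0$ uniformly over $|v'|\le1$.

Take $v'=P_t\operatorname{sgn}(P_tv)$, so that $\|P_tv\|_1=\mathbb E[vv']$ and $T^2\mathcal E(v',v')\le1/t$. The gap of the dynamics with a frozen skeleton gives $\|v'-\Pi\Pi'v'\|_2\le C/(K\sqrt t)$. Let $T\to\infty$ and then $K\to\infty$. ∎

*Proof of Theorem 2.5.* We first show that, for $\psi\in\mathcal C$,
$$T^2\mathcal Le^{i\mathcal Z(\psi)}+\big(i\mathcal Z(\mathsf A\psi)+\|\psi\|^2\big)e^{i\mathcal Z(\psi)}\quad\text{is negligible}.\tag{4.2}$$
The first summand is at most $T^2|\mathcal L\mathcal Z(\psi)|+T^2\Gamma(\mathcal Z(\psi),\mathcal Z(\psi))$ in modulus. It is bounded in $L^2$ by Lemma 4.1 and (4.1).

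Now test against $e^{i\mathcal Z(\psi')}$. By reversibility, Taylor expansion and Lemma 4.2, the first summand gives $\langle\psi,\psi'\rangle\mathbb Ee^{i\mathcal Z(\psi+\psi')}+o(1)$. By Lemma 2.8(a) and Gaussian integration by parts, the second gives the negative of this. So (4.2) holds.

Put $\psi^t=e^{-t\mathsf A}\psi$. We claim that
$$\Big\|P_te^{i\mathcal Z(\psi)}-\exp\Big(i\mathcal Z(\psi^t)-\int_0^t\|\psi^r\|^2dr\Big)\Big\|_1\to0.\tag{4.3}$$
Take a cutoff $\zeta\in C^\infty_c(0,1)$ equal to $1$ on $[\delta,1-\delta]$, with $0\le\zeta\le1$ and $|\zeta'|\le C/\delta$. Let $v_t$ be the exponential in (4.3) with every $\psi^r$ replaced by $\zeta\psi^r$. Then
$$P_tv_0-v_t=\int_0^tP_{t-r}(T^2\mathcal L-\partial_r)v_r\,dr.$$
By (4.2), $(T^2\mathcal L-\partial_r)v_r$ is a negligible function minus $iv_r\mathcal Z(\varphi^r)$, where
$$\varphi^r=\mathsf A\big((\zeta-1)\psi^r\big)-(\zeta-1)\mathsf A\psi^r .$$
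The negligible part contributes $o(1)$, by Lemma 4.3 and dominated convergence.

By Hardy's inequality, $(\zeta-1)\psi^r\to0$ in the form norm as $\delta\to0$, uniformly in $r\le t$. Hence the limiting variance $\langle\varphi^r,\mathsf A^{-1}\varphi^r\rangle$ of $\mathcal Z(\varphi^r)$ tends to zero. Also $\zeta\psi^t\to\psi^t$ uniformly, and $\|\mathcal Z_n(x)\|_2\le C_n$ in every column. This proves (4.3).

Formula (4.3) is the transition formula of the limiting equations. The Markov property and $L^2$ approximation of the test functions now give the theorem. ∎

## 5. Proof of Theorem 2.6 and Corollary 2.7

The law $\mu_t$ has an increasing density, by Lemma 3.1.

**Step 1: mean and variance.** Expand the solution of (2.2) in sines. At time $t_*+t$, all terms but the first have total size $o(1)$ in $u_{\mu_t}$. So
$$u_{\mu_t}(x)=c_Te^{-\lambda t}\sin(\pi x/T)+o(1),\qquad c_T\asymp1 .\tag{5.1}$$
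With (3.2), this gives $\mu_t|\mathcal Z_n(x)|\le C_n(1+e^{-\lambda t})$ for all $x$ and large $T$. Also $\mu_t(\Phi)\to e^{-\lambda t}$.

Apply Lemma 3.2 with $R=\frac12\sin^2(\pi x/T)F^2$. It shows that $T^2\Gamma(\Phi,\Phi)=T^2\mathcal Lv+O(1)$ pointwise, for a bounded function $v$. The variance of $\Phi$ at time $t'$ is
$$2\int_0^{t'}e^{-2T^2\gamma(t'-r)}P_r\big(T^2\Gamma(\Phi,\Phi)\big)(\mathbf s^+)\,dr .$$
Integration by parts gives $\operatorname{Var}_{\mu_t}\Phi\le C$, with $C$ independent of $t$.

**Step 2: $\mu_t$ is tame.** Under a monotone coupling with $\mathbb P$, the distance $d_x$ is tight by (5.1). It remains to control the frozen regions.

Fix a small $\delta>0$ and let $k=\lfloor\delta T\rfloor$. Let $\mathbf s$ start from $\mathbf s^+$, let $\mathbf s'$ be stationary, and put $\tilde s^i_x=s'^i_{x+k}+k$. The holes of $\tilde{\mathbf s}$ jump at the rates $c(y-k,z-k)$. By (2.1),
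$$c(y,z)=\frac{g(z)}{|[(z-y)/2]|\,g((y+z)/2)}.$$
Since $g$ is log-convex, the shifted rates are larger for moves that raise paths and smaller for moves that lower them. So with common clocks, a configuration below $\tilde{\mathbf s}$ that uses the original rates stays below $\tilde{\mathbf s}$.

Let $V_x=Z_x(\mathbf s)-Z_x(\mathbf s\wedge\tilde{\mathbf s})$. If $\mathbf s\wedge\tilde{\mathbf s}$ responds to the next clock with the original rates, it stays below both processes. Hence for $0<x<T-k$ the drift of $V_x$ is at most $V_{x-1}+V_{x+1}-[2]V_x$. Because steps are $\pm1$, we also have $V_0=V_{T-k}=0$.

This interval is shorter than $[0,T]$, so $\mathbf EV_x$ decays at a rate at least $(1+c\delta)\gamma$. Initially $V_x=O(T^2)$, and $e^{-T^2\gamma t_*}\asymp1/T$. Therefore, at time $t_*+t$,
$$\mathbf E\sum_i\big(s^i_x-s'^i_{x+k}-k\big)_+=o(T).\tag{5.2}$$
The same argument works with $x-k$ in place of $x+k$.

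Let $O^\pm_x(\eta)=\{s\in\mathfrak X_x:\pm\mathsf y_x(s)>1+\eta\}$. Under $\mathbb P$ each such set is full or vacant, in the sense of Lemma 2.8(b). We show that, when nonempty, it has the same state under $\mu_t$. Take $\delta$ small in terms of $\eta$ and $x/T$.

If $O_x^+(\eta)$ is full or $O_x^-(\eta)$ is vacant, the claim follows from $\mu_t\succeq\mathbb P$. If $O^+_x(\eta)$ is vacant, then so is $O^+_x(\eta/2)$. In this case (5.2) gives $s^N_x\le s'^N_x+2k+o(T)$, which suffices.

Suppose finally that $O^-_x(\eta)$ is full. For $|x'-x|\le k$, the lowest path of $\mathbf s'$ meets $O^-_{x'}(\eta/4)$, so these sets are full too. None of these $x'$ equals $T-S$, since this would give a stack of size $cT$, contrary to Lemma 2.8(c). By symmetry, suppose that $x+k<T-S$.

Consider the paths whose lowest possible position in column $x$ lies in $O_x^-(\eta/2)$. For each of them, $s'^i_{x+k}+k$ equals that position. By (5.2), all but $o(T)$ of these paths of $\mathbf s$ are in their lowest position. If one path is in its lowest position, so are all paths below it. Hence $O^-_x(\eta)$ is full under $\mu_t$.

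**Step 3: transfer from $\mathbb P$ to $\mu_t$.** Let $v$ be a bounded sequence of functions satisfying
$$|v(\mathbf s)-v(\mathbf s')|\le\sum_xc_xd_x(\mathbf s,\mathbf s'),\qquad c_x\ge0,\quad\sum_xc_x\le C.$$
We claim that if $v\to0$ in $\mathbb P$-probability, then $\mu_t|v|\to0$.

By Step 2 and Lemma 2.10(a), $\mu_t\Pi\Pi'|v|\to0$ for each fixed $K$. The kernels $\Pi$ and $\Pi'$ act on $u_\mu$ by interpolating between skeleton columns with solutions of $u(x-1)+u(x+1)=[2]u(x)$. By (5.1), they change $u_{\mu_t}$ by $O(K^{-2})+o(1)$. Lemma 3.1 and (3.2) then give $\limsup\mu_t|v|\le CK^{-2}$. Now let $K\to\infty$.

**Step 4: the limit of the modes.** Fix $\psi\in\mathcal C$ and $r>0$. Both terms in (4.3) satisfy the Lipschitz condition of Step 3, the first because of the coupling in Section 3. Apply Step 3 to $\mu_{t-r}$. This gives
$$\mu_t\big(e^{i\mathcal Z(\psi)}\big)=\exp\Big(-\int_0^r\|\psi^{r'}\|^2dr'\Big)\,\mu_{t-r}\big(e^{i\mathcal Z(\psi^r)}\big)+o(1).$$
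As $r\to\infty$, the integral tends to $\frac12\langle\psi,\mathsf A^{-1}\psi\rangle$.

Since $\mathsf a^2\le1/4$, the potential of $\mathsf A_n$ exceeds that of $\mathsf A_1$ by at least $12$ when $n\ge2$. The maximum principle and the sine expansion therefore give, uniformly in $\mathsf x$,
$$\psi^r_n(\mathsf x)=\mathbf 1_{n=1}\,2\theta e^{-\lambda r}\sin\pi\mathsf x+O(e^{-(\lambda+1)r}),\qquad\theta=\int_0^1\psi_1(\mathsf x)\sin\pi\mathsf x\,d\mathsf x.$$
By Step 1, the remainder contributes $O(e^{-r})$ to $\mathcal Z(\psi^r)$ in $L^1(\mu_{t-r})$. The main term contributes $\theta\sqrt{2/(T^2\gamma)}\,e^{-\lambda r}\Phi$. By the variance bound, this is within $O(e^{-\lambda r})+o(1)$ of $\theta m\sqrt{2/\lambda}$.

Let $T\to\infty$ and then $r\to\infty$. Under $\mu_t$, the variables $\mathcal Z(\psi)$ converge to the Gaussian field of Lemma 2.8(a), with the first mode shifted by $m\sqrt{2/\lambda}\sin\pi\mathsf x$. In particular $\Phi$ converges in law to $\mathcal N(m,1)$. The convergence extends to single columns: apply Step 3 to $1\wedge|\mathcal Z_n(x)-\mathcal Z(\psi)|$, where $\psi$ is a slowly shrinking approximate delta function.

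Let $\nu$ have density proportional to $R_T\wedge e^{m\Phi-m^2/2}$. Choose $R_T\to\infty$ so slowly that this density is bounded in $L^2$. Then $\nu$ is tame, and its modes have the limit just found. By Lemma 2.10(b),
$$\|\mu_t\Pi\Pi'-\nu\Pi\Pi'\|_{\rm TV}\to0\quad\text{for every fixed }K\ge K_0.\tag{5.3}$$

**Step 5: finer skeletons.** Fix a large $K_1$. Let $K$ run through $K_1,2K_1,4K_1,\dots$, ending at the last value not exceeding $2\log T$. Let $\Lambda$ and $\Lambda'$ be the even and odd skeletons at scale $K$. Starting from $\mu^{K_1}=\mu_t$ and $\nu^{K_1}=\nu$, define
$$\mu^{2K}=\mu^KP^\Lambda_{K^{-1/4}}P^{\Lambda'}_{K^{-1/4}},\qquad\nu^{2K}=\nu^K\Pi\Pi',\qquad\Delta_K=\|\mu^K\Pi\Pi'-\nu^{2K}\|_{\rm TV}.$$
The total time used is at most $CK_1^{-1/4}$. The densities of the $\nu^K$ remain bounded in $L^2$. The functions $u_{\mu^K}$ remain bounded by the maximum principle.

By Lemma 3.1, $\mu^{2K}\succeq\mu^K\Pi\Pi'$. Between frozen columns, solutions of (2.2) relax at rate at least $cK^2$. So (3.2) couples these two laws with
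$$\mathbf Ed_x\le Ce^{-cK^{7/4}}\quad\text{for all }x.\tag{5.4}$$
Combine this coupling with an optimal coupling of $\mu^K\Pi\Pi'$ and $\nu^{2K}$. Then apply Markov's inequality and Lemma 2.10(c) at scale $2K$. Since $\nu^{2K}(\mathcal G_{2K}^c)\le Ce^{-K}$ by Cauchy–Schwarz, we obtain
$$\Delta_{2K}\le\Delta_K+CKe^{(2K)^{3/2}-cK^{7/4}}+Ce^{-K}.$$

By (5.3), $\Delta_{K_1}\to0$, and the increments have an arbitrarily small sum if $K_1$ is large. At the last scale $K>\log T$, so (5.4) makes the two coupled configurations equal with probability tending to one.

We conclude from Lemma 3.1 that for all $\eta,\delta>0$ and large $T$, there are a law $\tilde\mu$ and a $\mathbb P$-preserving Markov kernel $\mathcal Q$ such that
$$\tilde\mu\succeq\mu_{t+\eta},\qquad\|\tilde\mu-\nu\mathcal Q\|_{\rm TV}\le\delta.\tag{5.5}$$

**Step 6: conclusion.** Let $f_t=d\mu_t/d\mathbb P$. For $z\ge0$ the event $E=\{f_{t+\eta}>z\}$ is increasing. By (5.5) and Jensen's inequality,
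$$\mathbb E(f_{t+\eta}-z)_+=\mu_{t+\eta}(E)-z\mathbb P(E)\le\mathbb E\Big(\frac{d\nu}{d\mathbb P}-z\Big)_++\delta .$$
Replace $t$ by $t-\eta$, and let $\delta,\eta\to0$ after $T\to\infty$. With $\mathcal N$ a standard Gaussian variable and $Y=e^{m\mathcal N-m^2/2}$, we get
$$\limsup\mathbb E(f_t-z)_+\le\mathbf E(Y-z)_+\quad\text{for all }z\ge0.$$
This proves uniform integrability.

Let $(f,\mathcal N)$ be a subsequential limit in law of $(f_t,\Phi)$ under $\mathbb P$. Integrating the last bound over $z$ gives $\mathbf Ef^2\le\mathbf EY^2$. Step 4 and uniform integrability give $\mathbf E[f\mid\mathcal N]=Y$. Together these force $f=Y$. The total variation distance therefore converges to $\frac12\mathbf E|Y-1|=\operatorname{erf}(m/2\sqrt2)$. ∎

*Proof of Corollary 2.7.* For (a), apply Theorem 2.6 at the earliest time under consideration. The process is then the stationary process of Theorem 2.5, tilted in the limit by $e^{m\Phi-m^2/2}$ at that time. This tilt produces the stated shift.

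For (b), reversibility writes the ratio as $\mathbb E[f^+f^-]$, where $f^\pm$ are the densities at time $t/2$ started from $\mathbf s^\pm$. Theorem 2.6 applies to both, by reflection, with parameters $m_+$ and $-m_-$ such that $m_+m_-=e^{-c}$.

By Lemma 3.1, an increasing and a decreasing function are negatively correlated under $\mathbb P$. So $\mathbb E[(f^\pm-z)_+f^\mp]\le\mathbb E(f^\pm-z)_+$, and we may truncate both densities. The limit is the Gaussian integral $e^{-m_+m_-}$. ∎

## 6. Proofs of Lemmas 2.8 and 2.10

Let $K_0\le K\le2\log T$ and $T/4K\le x\le T-T/4K$. For $|j|\le T/K^2$, (2.3) gives
$$cT/\sqrt K\le a_N\le CT,\qquad|a_{N+j}-a_N|+|b_{N+j}-b_N|\le CK|j|\,a_N/T.\tag{6.1}$$
The column $\xi_x$ is determinantal, with projection kernel $\mathcal K(y,y')=\sum_{k<N}\phi_k(y)\phi_k(y')$.

Put $U_\xi(y)=\log w_x(y)+2\sum_{s\in\xi\setminus\{y\}}\log|F(y)-F(s)|$. For $s\in\xi$ and $y\notin\xi$,
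$$\frac{\mathbb P(\xi\setminus\{s\}\cup\{y\})}{\mathbb P(\xi)}=\frac{e^{U_\xi(y)-U_\xi(s)}}{(F(y)-F(s))^2}.\tag{6.2}$$
By (2.5) and its reversed version, $|\log(w_x(s+2)/w_x(s))|\le C\log(CT/d)$, where $d$ is the distance from $s+1$ to the ends of $\mathfrak X_x$. Summing this bound, and estimating the logarithmic terms directly, we find
$$|U_\xi(y)-U_\xi(y')|\le C|y-y'|\log\frac{CT}{|y-y'|}\le C\sqrt{T|y-y'|}.\tag{6.3}$$

*Proof of Lemma 2.8(b).* Let $|\mathsf y(y)|>1+K^{-3}$. For $|k-N|\le T/K^5$, the recurrence and (6.1) give
$$|\phi_k(y)|\le(1-cK^{-3})\max_\pm|\phi_{k\pm1}(y)|.$$
Since $|\phi_k|\le1$, iteration bounds $|\phi_N(y)|$ and $|\phi_{N-1}(y)|$ by $e^{-cT/K^8}$. The Christoffel–Darboux formula then gives
$$\mathcal K(y,y)(1-\mathcal K(y,y))=\sum_{y'\ne y}\mathcal K(y,y')^2\le e^{-T^{2/3}}.$$
So these sites follow a deterministic pattern, except with probability $CTe^{-T^{2/3}}$. The pattern cannot have a point next to a hole, because by (6.2) and (6.3) exchanging the two would reduce probabilities by a factor of at most $e^{C\sqrt T}$. ∎

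*Proof of Lemma 2.8(a).* The variance in question is $\frac12\sum(G(y)-G(y'))^2\mathcal K(y,y')^2$. Comparison with $G=F$ gives the bound.

The Gaussian limit is that of [D, DDL]. We derive it in a form needed below. Let $\mathsf p_n$ be the centred sum over $s\in\xi_x$ of twice the $n$-th Chebyshev polynomial at $\mathsf y_x(s)$, without truncation. By part (b), $\mathcal Z_n=(\mathsf a+o(1))\mathsf p_n/n+o(1)$ off an event of probability $O(e^{-\sqrt T})$.

By (6.1), near the index $N$, multiplication by twice that polynomial converges entrywise to the map $\phi_k\mapsto\phi_{k+n}+\phi_{k-n}$. Identify $Q_\kappa$ with the Schur function $s_\kappa$. By the Murnaghan–Nakayama rule, multiplication by $\mathsf p_n$ then converges to $p_n+n\,\partial/\partial p_n$, where $p_n$ is the power sum. These are sums of independent creation and annihilation operators. Hence the variables $\mathsf p_n/\sqrt n$ converge, with all moments, to independent standard Gaussians.

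Each $Q_\kappa$ is a symmetric polynomial of degree $|\kappa|$ in the $F(s)$. It is thus a polynomial of bounded degree in $\mathsf p_1,\dots,\mathsf p_{|\kappa|}$. Its coefficients converge, since the limiting Gaussian law is nondegenerate. The limits with $|\kappa|=d$ form an orthonormal basis, the same in every column, for the span of the Hermite products
$$\prod_nH_{k_n}(\mathsf p_n/\sqrt n),\qquad\sum_nnk_n=d.\tag{6.4}$$

Put $\tau(\mathsf x)=\frac12\log\big(\sinh\beta\mathsf x/\sinh\beta(1-\mathsf x)\big)$. The product in (2.4) telescopes, and $\sigma_\kappa^{x,x'}\to e^{-|\kappa|(\tau(\mathsf x')-\tau(\mathsf x))}$. By the Markov property of the columns, the $\mathsf p_n$ converge to independent Ornstein–Uhlenbeck processes in $\tau$, with rates $n$.

For $\mathsf x\le\mathsf x'$, the limiting covariance of $\mathcal Z_n$ is therefore $u_n^+(\mathsf x)u_n^-(\mathsf x')/n$, where $u_n^\pm=\mathsf ae^{\pm n\tau}$. We have $\tau'=1/(2\mathsf a^2)$ and $(u_1^\pm)''=\beta^2u_1^\pm$. It follows that the $u_n^\pm$ solve $\mathsf A_nu=0$ and have Wronskian $n$. Since $u_n^+$ and $u_n^-$ vanish at $0$ and $1$ respectively, the covariance is the kernel of $\mathsf A_n^{-1}$. ∎

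*Proof of Lemma 2.8(c).* Suppose the stack passes through $(x-1,u)$, $(x,u\pm1)$ and $(x+1,u)$, for $u$ in a set $I$ of $n$ consecutive sites. Let $W=\prod_{u\in I}\hat P_{x-1}(u,u\pm1)\hat P_x(u\pm1,u)$.

We get an upper bound by letting the other paths ignore the stack in column $x$. They still cannot cross it, and their total weight is a minor of $\hat P_{x-1}\hat P_x$. Expand the determinants $\det[\phi_k^{x\pm1}(s)]$ along $I$, and sum over the other paths using orthonormality. This bounds the probability by
$$W\sum_{E\subset\{0,\dots,N-1\},\,|E|=n}\frac{\det[\phi^{x-1}_k(u)]_{E\times I}\,\det[\phi^{x+1}_k(u)]_{E\times I}}{\prod_{k\in E}\sigma_k^{x-1}\sigma_k^x}.$$

Let $c_1>0$ be a lower bound for $(\sigma_k^{x-1})^2$ and $(\sigma_k^x)^2$ over $k<N$, and put $\varphi(z)=1/\max(z,c_1)$. By Cauchy–Schwarz and Cauchy–Binet, the last display is at most
$$W\,\Big(\det\varphi(\hat P_{x-1}\hat P_{x-1}^*)_{I\times I}\cdot\det\varphi(\hat P_x^*\hat P_x)_{I\times I}\Big)^{1/2}.\tag{6.5}$$
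By Fischer's inequality, (6.5) is submultiplicative when $I$ is split into blocks. So it suffices to find one $n_0$ for which it is at most $1/2$ on all blocks of size $n_0$.

By (2.5), $\hat P_x(s,s\pm1)=\theta_\pm(x/T,s/T)+o(1)$ for continuous functions $\theta_\pm$ with values in $[0,1]$. The product $\theta_+\theta_-$ vanishes at the ends of the column, so blocks near the ends satisfy the bound. Elsewhere, (6.5) is asymptotic to the Toeplitz determinant with symbol
$$\theta_+\theta_-\,\varphi\big(|\theta_+e^{iz}+\theta_-|^2\big)\le\frac1{\max(|1+e^{iz}|^2,c_1)}.$$
The logarithm of the right side has negative integral, since $\int\log|1+e^{iz}|\,dz=0$. Szegő's limit theorem now provides $n_0$. ∎

We turn to Lemma 2.10. For a column $\xi$, define a matrix $A=A(\xi)$ by
$$\phi_{N+i}(s)=\sum_{j=0}^{N-1}A_{ij}\,\phi_{N-1-j}(s)\qquad(s\in\xi,\ i\ge0).$$
Up to sign, the $Q_\kappa(\xi)$ are the minors of $A$, with rows and columns given by the Frobenius coordinates of $\kappa$.

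Since $\sigma^x_{k+1}\le e^{-c/T}\sigma^x_k$, there is $\vartheta=c_0/K$ such that $\sigma_\kappa^{x_j,x_{j+1}}\le e^{-\vartheta|\kappa|}$ along the skeleton. Put
$$B_{ij}=e^{-\vartheta(i+j+1)}A_{ij},\qquad\mathbf v(\xi)=\big(e^{-\vartheta|\kappa|}Q_\kappa(\xi)\big)_\kappa .$$
We use the Hilbert–Schmidt norm for matrices. Then
$$\|B\|^2\le\|\mathbf v\|^2=\det(1+B^*B)\le e^{\|B\|^2},\qquad\mathbb E\|\mathbf v\|^2\le\prod_{n\ge1}(1-e^{-2\vartheta n})^{-1}\le e^{CK}.\tag{6.6}$$
For consecutive skeleton columns, (2.4) shows that $\mathsf k(\xi,\cdot)\in L^2$ is the image of $\mathbf v(\xi)$ under a linear contraction.

Let $\Theta(\xi)$ be $N$ plus the sum of all the ratios (6.2). Then $\mathbb E\Theta\le CT^2$. For $s\in\xi$, take the element of $\operatorname{span}\{\phi_k:k<N\}$ that agrees with $\delta_s$ on $\xi$. The squared norms of these interpolants sum to $\Theta$, so Cauchy–Schwarz gives $A_{ij}^2\le\Theta$.

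Suppose that $d_x(\xi,\xi')\le M$, and that every point and every hole of $\xi'$ in $\mathfrak X_x$ is within $\eta T$ of a site of the same kind for $\xi$. The two counting functions differ by at most $\sqrt{MT}$. Summation by parts gives $|U_\xi-U_{\xi'}|\le C\sqrt{MT}\log T$. With (6.2) and (6.3), this yields
$$\log\Theta(\xi')\le\log\Theta(\xi)+C\sqrt\eta\,T+C\sqrt{(1+M)T}\log T.\tag{6.7}$$

**Lemma 6.1.** *Suppose $\xi'$ is obtained from $\xi$ by at most $MT$ exchanges of neighbouring sites, all within $|\mathsf y|\le1+2K^{-3}$. Suppose also that $\Theta(\xi),\Theta(\xi')\le e^{T/K^6}$. Then*
$$\|B(\xi')-B(\xi)\|\le(e^{K^CM}-1)(1+\|B(\xi)\|)^2+e^{-\sqrt T}.$$

*Proof.* Entries with $\max(i,j)>T/K^4$ contribute at most $e^{-\sqrt T}$, because $A_{ij}^2\le\Theta$. For the rest of the proof, norms are restricted to the other entries.

Let $J$ be multiplication by $F$. Write it in blocks, where $-$ refers to the indices $k<N$ and $+$ to the indices $k\ge N$. The blocks $J_{+-}$ and $J_{-+}$ have the single nonzero entry $a_N$. The space $\ell^2(\xi)$ is the graph of $A$ and is invariant under $J$, so
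$$J_{+-}+J_{++}A=A(J_{--}+J_{-+}A).\tag{6.8}$$
The matrix $J_{--}+J_{-+}A$ has eigenvectors $(\delta_s)_-$ and eigenvalues $F(s)$, for $s\in\xi$.

Consider a single exchange, moving a point from $y$ to $y'$, and put $H=A'-A$. The matrix $H$ annihilates $(\delta_s)_-$ for $s\in\xi\cap\xi'$. So it has rank one, and
$$H(J_{--}+J_{-+}A)=F(y)H,\qquad H(J_{--}+J_{-+}A')=F(y')H.$$
Subtracting the two versions of (6.8) then gives $(J_{++}-AJ_{-+})H=F(y')H$. Taking traces of the matrices $J_{--}+J_{-+}A$ and $J_{--}+J_{-+}A'$ gives
$$H_{00}=(F(y')-F(y))/a_N=O(\sqrt K/T).$$

With $H_{-1,0}=H_{0,-1}=0$, the first column and first row of $H$ therefore satisfy
$$\begin{aligned}a_{N+i+1}H_{i+1,0}+(b_{N+i}-F(y'))H_{i0}+a_{N+i}H_{i-1,0}&=a_NA_{i0}H_{00},\\ a_{N-1-j}H_{0,j+1}+(b_{N-1-j}-F(y))H_{0j}+a_{N-j}H_{0,j-1}&=-a_NA_{0j}H_{00}.\end{aligned}$$

By (6.1), the transfer matrices of each recurrence are within $CK^{-3}$ of one bounded matrix whose eigenvalues have modulus one. Triangularize that matrix unitarily and conjugate by $\operatorname{diag}(1,K^{-3/2})$. This shows that a product of $n$ transfer matrices has norm at most $CK^{3/2}e^{CK^{-3/2}n}\le CK^{3/2}e^{\vartheta n/2}$.

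Let $\Omega$ be one plus the larger of the norms of the first row and first column of $B$. By variation of constants and Young's inequality, the exchange changes each of these vectors by at most $K^C|H_{00}|\Omega$. Since $H_{ij}=H_{i0}H_{0j}/H_{00}$, it changes $B$ by at most $K^C\Omega^2/T$. Each exchange multiplies $\Omega$ by at most $1+K^C/T$. Summing over the exchanges proves the lemma. ∎

*Proof of Lemma 2.10.* Given the even columns, the odd ones are independent under $\Pi$. With respect to its stationary law, column $x_j$ has the density
$$\frac{\mathsf k(\xi_{x_{j-1}},\cdot)\,\mathsf k(\cdot,\xi_{x_{j+1}})}{\mathsf k(\xi_{x_{j-1}},\xi_{x_{j+1}})}.\tag{6.9}$$
Here $\mathsf k=1$ if one of the two columns is $0$ or $T$. Since $\Pi'$ uses only the odd columns, it suffices to study (6.9).

*Part (c).* Let $\mathcal G_K$ be the event that the denominators in (6.9) are at least $e^{-2K}$, and that each interior even column is frozen as in Lemma 2.8(b), with $\Theta\le e^{\sqrt T}$ and $\|\mathbf v\|\le e^{CK}$. Under the joint law, $\mathsf k<z$ has probability at most $z$. With (6.6), this gives $\mathbb P(\mathcal G_K)\ge1-e^{-K}$.

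Put $M=e^{-K^{3/2}}$. Each even column of $\mathbf s'$ is obtained from that of $\mathbf s$ by at most $MT/2$ exchanges. These occur within $MT$ of a site where $\mathbf s$ has a point next to a hole. So Lemma 6.1 applies, with $\Theta$ controlled by (6.7) for $\eta=M$.

On the complex ball of radius $(1+\|B\|)^{-1}$ about $B$, the norm $\|\mathbf v\|$ changes by a bounded factor. Cauchy's estimate therefore shows that $\mathbf v$ changes by at most $e^{CK}M$. Each density (6.9) then changes by at most $e^{CK}M$ in $L^1$. Summing over $j$ proves (c).

*Parts (a) and (b).* We first show that $\|B(\xi')\|$ is tight under a tame law, for every fixed $\vartheta>0$. Let $\xi$ be the column coupled to $\xi'$ in Definition 2.9.

For $|k-N|\le cT$, the recurrence shows, by taking moments, that the law of $F/T$ under $\phi_k^2$ is asymptotically the arcsine law on $T^{-1}[b_k-2a_k,b_k+2a_k]$. Sum over such $k<N$, and separately over such $k\ge N$. It follows that any fixed subinterval of $\{|\mathsf y|<1\}$ contains, in $\mathbb P$-expectation, at least $cT$ points and at least $cT$ holes. The variances of these counts are $O(T)$.

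So with probability tending to one, (6.7) applies with arbitrarily small $\eta$, and $\log\Theta(\xi')=o(T)$. The two columns agree outside any fixed neighbourhood of $\{|\mathsf y|\le1\}$, so they are joined by $Td_x/2$ exchanges inside it. Lemma 6.1, used at an arbitrarily large fixed scale, gives the tightness. By (6.6), $\mathbf v$ is then tight in $\ell^2$ for every $\vartheta>0$.

Each $Q_\kappa$ is a polynomial in the $\mathsf p_n$ with convergent coefficients. Hence the limit law of the modes determines the joint limit law of the vectors $\mathbf v$. Moreover, $\mathsf p_n$ is a linear combination of the $A_{ij}$ with $i+j<n$. Its coefficients tend to $1$ when $i+j=n-1$, and to $0$ otherwise. So any limit of the sequence $(\mathsf p_n)$ grows subexponentially in $n$.

By (6.4), the limit of $\mathsf k$ at two tame columns is thus the convergent product of Mehler kernels
$$\prod_{n\ge1}\frac1{\sqrt{1-r^{2n}}}\exp\Big(\frac{2r^n\mathsf p_n\mathsf p_n'-r^{2n}(\mathsf p_n^2+\mathsf p_n'^2)}{2n(1-r^{2n})}\Big),\qquad r=e^{-|\tau-\tau'|}.$$
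This product is strictly positive. So the denominators in (6.9) are bounded away from zero in probability.

For (b), couple the two laws so that the differences of the vectors $\mathbf v$ tend to zero in probability. The differences of the densities (6.9) then tend to zero in $L^1$.

For (a), tightness of $\mathbf v$ implies that each factor in the numerator of (6.9) is, with high probability, close in $L^2$ to a bounded finite combination of the $Q_\kappa$. These have bounded fourth moments. Hence the law of the odd skeleton is contiguous to the product of its stationary marginals. That product is in turn contiguous to the joint stationary law, because the kernels $\mathsf k$ between successive odd columns have positive limits under it. ∎
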